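\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheoremstyle{slanted}{6pt}{6pt}{\slshape}{}{\bfseries}{.}{ }{}
\theoremstyle{slanted}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bS}{\mathbb S}
\newcommand{\bA}{\mathbb A}
\newcommand{\bV}{\mathbb V}
\newcommand{\g}{\mathfrak g}
\newcommand{\tg}{\tilde{\mathfrak g}}
\newcommand{\tG}{\tilde G}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\n}{\mathfrak n}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{The homogeneous quantizations\\ of a non-compact semisimple Lie group}
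\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected semisimple Lie group with finite centre and no compact simple factor. We determine all factors on which $G$ acts integrably and ergodically. These are the operator algebraic counterparts of its symplectic homogeneous spaces with compact stabilizers. Each of them is the algebra of all operators in a projective discrete series representation. Nothing is assumed about the type of the factor or about a classical limit. The proof constructs a partial quantum moment map, by a phase space argument that applies to every non-compact Lie group. For the group $PSL_2(\R)$ of the hyperbolic plane we list all integrable ergodic actions, factorial or not. This is the non-compact counterpart of Wassermann's classification for $SU(2)$, and it shows that $PSL_2(\R)$ has no non-trivial unitary Drinfel'd twist.
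\end{abstract}

\section{Introduction}
\subsection{Motivations}
Deformation quantization \cite{BFFLS} replaces the pointwise product of functions on a phase space by a non-commutative one. In its non-formal version the new product generates an operator algebra. The model is Weyl's product on $\R^{2n}$, which generates the algebra of all bounded operators on $L^2(\R^n)$. The translations of phase space act on this algebra, and the action has two properties that make sense for any group.

An action $\alpha$ of a Lie group $G$ on a von Neumann algebra $N$ is called
\begin{enumerate}
\item[(i)] {\sl ergodic} if its only fixed points are the scalars;
\item[(ii)] {\sl integrable} \cite{CT} if the positive elements $x$ for which $\int_G\alpha_g(x)\,{\rm d}g$ is bounded span a $\sigma$-weakly dense subspace.
\end{enumerate}
The commutative algebras with both properties are the $L^\infty(G/K)$ with $K$ compact. Every invariant, strongly closed Hilbert algebra of integrable functions on such a space ($G$ unimodular) also gives an action with both properties; see Appendix \ref{closed}. So these actions are the quantum homogeneous spaces of $G$ with compact stabilizers. The symplectic ones, which have no classical observables, are those for which $N$ is a {\sl factor}.

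Bieliavsky, Detournay and Spindel \cite{BDS} ask for all associative products compatible with a given symmetry group, with particular attention to non-compact groups. They describe the invariant star products on the hyperbolic plane by explicit integral kernels. The operator algebras known to lie behind such products come from the projective discrete series of $SL_2(\R)$, through the calculi of Berezin \cite{Be}, of A. and J. Unterberger \cite{UU}, and of Bieliavsky \cite{Bi}. More generally, an irreducible square-integrable projective representation $\pi$ of any $G$ gives an integrable ergodic action $\Ad\pi$ on $B(H_\pi)$. The question is whether anything else can occur. It can for the torus, whose Weyl product generates a factor of type II$_1$ for irrational values of the parameter. There the translation flows have no quantum Hamiltonians. The formal classification of star products does not see this phenomenon.

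For compact groups the question goes back to H\o egh-Krohn, Landstad and St\o rmer \cite{HLS}. Wassermann \cite{Wa} answered it for $SU(2)$, and Rieffel \cite{Ri1} used this work to exclude invariant strict deformation quantizations of the sphere; see also \cite{NT} and \cite[Question 15]{Ri2}. For non-compact non-abelian groups the literature consists mainly of constructions. De Commer \cite{DC} developed the theory of Galois objects, which are the integrable ergodic actions whose crossed product is a factor. Every unitary Drinfel'd twist defines one. Bieliavsky, Gayral, Neshveyev and Tuset \cite{BGNT} described the Galois objects that are factors of type I and obtained twists on subgroups of affine groups. To our knowledge, the integrable ergodic actions on factors have not been determined for any non-compact semisimple group.

\subsection{What is done in this paper}
Lie groups are second countable and von Neumann algebras have separable preduals. Our main result is the following.

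\begin{theo}\label{A}
Let $G$ be a connected semisimple Lie group with finite centre and no compact simple factor. Every integrable ergodic action of $G$ on a factor is isomorphic to $(B(H_\pi),\Ad\pi)$, where $\pi$ is an irreducible square-integrable projective unitary representation of $G$.
\end{theo}

Such representations exist exactly when $G$ has a compact Cartan subgroup, and they are then classified \cite{HC2,Wo}. Thus $SL_2(\C)$, and $SL_n(\R)$ for $n\geq3$, have no integrable ergodic action on any factor.

The classical model for Theorem \ref{A} is the fact that a homogeneous symplectic manifold of a semisimple group has a moment map, and so covers a coadjoint orbit. The quantum form of a moment map is the statement that the group acts by inner automorphisms. We prove a part of this statement for all non-compact Lie groups. An integrable ergodic action has a canonical weight $\varphi$. We put $\tG=G$ if $\varphi$ is a trace. Otherwise we put $\tG=G\times\R$ and let $\R$ act by the modular group of $\varphi$. The Lie algebra of $\tG$ is denoted by $\tg$.

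\begin{theo}\label{B}
Let a non-compact Lie group $G$ act integrably and ergodically on a factor $N$. There is a non-zero ideal $\h\subset\tg$ such that $\alpha_{\exp X}$ is inner for every $X\in\h$, and such that $\h=\tg$ only if $N$ is of type I.
\end{theo}

An action on an algebra with a centre is induced from an action of a closed subgroup on a factor (Proposition \ref{induced}). For the group of the hyperbolic plane all closed subgroups can be treated. Let $\bS\subset PSL_2(\R)$ be the connected $ax+b$ group, and let $H_\pm$ be the spaces of its two infinite-dimensional irreducible representations.

\begin{theo}\label{C}
The integrable ergodic actions of $G=PSL_2(\R)$ are, up to isomorphism, the natural actions on
\begin{enumerate}
\item[(i)] $L^\infty(G/K)$, where $K$ is a closed subgroup of $SO(2)$;
\item[(ii)] the two induced algebras $\Ind_\bS^G B(H_\pm)$;
\item[(iii)] $B(H_\pi)$, where $\pi$ is the holomorphic or antiholomorphic projective discrete series representation of real weight $\nu>1$.
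\end{enumerate}
\end{theo}

\begin{coro}\label{D}
No Galois object of a non-trivial group as in Theorem \ref{A} is a factor. The only Galois object of $G=PSL_2(\R)$ is $L^\infty(G)$. Hence every unitary Drinfel'd twist (dual unitary $2$-cocycle) on $PSL_2(\R)$ is a coboundary.
\end{coro}

The method is as follows. We regard the generators of $\tG$ on $L^2(N)$ as a momentum with values in $\tg^*$. A vector of $L^2(N)$ is like a kernel: it has a left position and a right position. A {\sl local frequency} is a direction in which the momentum can tend to infinity while both positions stay bounded. From each local frequency we build an operator that shifts the momentum in that direction, keeps the left position bounded and leaves the right position unchanged. If the local frequencies spanned $\tg^*$, we could measure the momentum of a vector and cancel it. We would get vectors of bounded momentum and bounded left position whose right position is arbitrarily remote, and this contradicts a Rellich lemma. So the local frequencies annihilate a non-zero ideal. That ideal acts norm continuously on a corner of $N$, and hence by inner automorphisms.

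Local frequencies are modelled on the Connes spectrum \cite{Co} and on Howe's wave front set of a representation \cite{Ho}. Inequality (\ref{bessel}) is the non-compact form of the basic estimate of \cite{HLS}, and the isometries behind it form the Galois map of \cite{DC}.

Two things are not done. We do not treat compact groups; Section \ref{semisimple} shows only that compact simple factors of $G$ split off as a tensor factor. For groups other than $PSL_2(\R)$, we do not list the actions induced from proper subgroups.

\section{Quantum homogeneous spaces}
\subsection{Definitions and first properties}\label{defs}
We use modular theory as in \cite{Ta2}. Let $\alpha$ be an ergodic action of a Lie group $G$ on $N$. Let ${\rm d}g$ be a left Haar measure and $\Delta$ the modular function. For $x\geq0$, the integral of $\alpha_g(x)$ is an invariant element of the extended positive cone of $N$, hence a scalar:
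\begin{equation}\label{phi}
\int_G\alpha_g(x)\,{\rm d}g\;=\;\varphi(x)\,1\;,\qquad\varphi(x)\in[0,\infty]\;.
\end{equation}
This defines a faithful normal weight with $\varphi\circ\alpha_g=\Delta(g)^{-1}\varphi$. The $\sigma$-weak closure of $\n=\{x:\varphi(x^*x)<\infty\}$ is an invariant left ideal, so it is $0$ or $N$. Thus the action is integrable as soon as
\begin{equation}\label{test}
\int_G\omega(\alpha_g(x))\,{\rm d}g<\infty\quad\text{for some non-zero $x\geq0$ and some normal state $\omega$.}
\end{equation}
We assume integrability from now on. If $G$ is unimodular and preserves a faithful normal semifinite trace, then $\varphi$ is a multiple of that trace, because its density is invariant.

Let $(H,\Lambda)$ be the GNS construction of $\varphi$. Denote its modular conjugation, operator and group by $J$, $\nabla$ and $\sigma$. Recall that
\begin{equation}\label{swap}
x\,J\Lambda(y)\;=\;JyJ\,\Lambda(x)\qquad(x,y\in\n)\;.
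\end{equation}
The actions $\alpha$ and $\sigma$ commute. They define an action of the group $\tG$ of the Introduction, again written $\alpha$. It is implemented by the unitary representation
\[
U_\gamma\Lambda(x)\;=\;\Delta(\gamma)^{1/2}\Lambda(\alpha_\gamma(x))\qquad(\gamma\in\tG)\;,
\]
which commutes with $J$ and $\nabla$. For an integrable function $k$ on $G$ or on $\tG$, we write $\alpha_k$ and $U(k)$ for the integrals of $\alpha$ and $U$ against $k$.

Let $A_0$ be the $*$-algebra of those $x\in\n\cap\n^*$ for which $\gamma\mapsto\alpha_\gamma(x)$ is norm continuous on $\tG$. Let $A$ be its norm closure. In the commutative case $A=C_0(G/K)$. Smoothing elements of $\n\cap\n^*$ shows that $A$ is $\sigma$-weakly dense in $N$. If $G$ is not compact, {\sl no element of $A$ is invertible}. Indeed, $A_0$ would otherwise contain an invertible element, and $\varphi(1)$ would be finite.

\subsection{Local compactness}
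We first prove analogues of the theorems of Rellich and Ascoli.

\begin{lem}\label{rellich}
For $y\in A$ and $k\in L^1(\tG)$, the operators $y\,U(k)$ and $JyJ\,U(k)$ are compact.
\end{lem}
\begin{proof}
Let $x_j\in\n$ be such that the $\Lambda(x_j)$ are orthonormal. By (\ref{phi}), the maps $\xi\mapsto(g\mapsto\alpha_g(x_j)\xi)$ are isometries $H\to L^2(G)\otimes H$ with mutually orthogonal ranges. For real $f\in C_c(G)$, Bessel's inequality applied to $f\otimes\xi$ gives
\begin{equation}\label{bessel}
\sum_j\|\alpha_f(x_j)^*\xi\|^2\;\leq\;\|f\|_2^2\,\|\xi\|^2\;.
\end{equation}
Take $x_j\in\n\cap\n^*$ and $\xi=J\Lambda(y)$ with $y\in A_0$. Put $f'=\Delta^{-1/2}f$. By (\ref{swap}),
\[
\alpha_f(x_j)^*J\Lambda(y)\;=\;J\,y\,U(f')\nabla^{1/2}\Lambda(x_j)\;.
\]
Since $\Lambda(\n\cap\n^*)$ is a core for $\nabla^{1/2}$, it follows that $y\,U(f')\nabla^{1/2}$ extends to a Hilbert--Schmidt operator. Hence $y\,U(f')\psi(\nabla)$ is compact for all $\psi\in C_c(0,\infty)$. Norm approximation gives the claim for $y\,U(k)$, and conjugation by $J$ gives the other one.
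\end{proof}

Call a family $(c_\lambda)$ in $N$ {\sl equicontinuous} if $\sup_\lambda\|\alpha_\gamma(c_\lambda)-c_\lambda\|\to0$ as $\gamma$ tends to the unit of $\tG$.

\begin{lem}\label{ascoli}
If a bounded equicontinuous net $(c_\lambda)$ tends $\sigma$-weakly to $0$, then $\|c_\lambda a\|\to0$ for all $a\in A$.
\end{lem}
\begin{proof}
Let $\xi\in H$ and $y\in A$. If $k$ is a probability density concentrated near the unit, $U(k)c_\lambda\xi$ is close to $c_\lambda\xi$, uniformly in $\lambda$. Also $JyJ\,U(k)c_\lambda\xi\to0$ by Lemma \ref{rellich}. Therefore $c_\lambda JyJ\xi\to0$, and $c_\lambda\to0$ strongly.

Now let $a\in A_0$. Inequality (\ref{bessel}) for a single element gives
\[
\|\alpha_f(c_\lambda a)\|\leq\|f\|_2\,\|c_\lambda\Lambda(a)\|\longrightarrow0\;.
\]
For a probability density $f$ concentrated near the unit of $G$, the element $\alpha_f(c_\lambda a)$ is close to $c_\lambda a$ in norm, uniformly in $\lambda$.
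\end{proof}

\begin{lem}\label{simple}
If $N$ is a factor, the $C^*$-algebra $A$ is simple.
\end{lem}
\begin{proof}
Let $a\in A$ be positive of norm one. Let $I$ and $I'$ be the closed ideals generated by $a$ and by $(a-\frac12)_+$. For $\gamma$ near the unit, $\alpha_\gamma(a)$ has norm at most $\frac12$ modulo $I$, so $\alpha_\gamma(I')\subset I$. As $N$ is a factor, an approximate unit $(a_\lambda)$ of $I'$ tends strongly to $1$. For a probability density $k$ supported near the unit, the $\alpha_k(a_\lambda)$ lie in $I$, are equicontinuous and tend $\sigma$-weakly to $1$. By Lemma \ref{ascoli}, $\alpha_k(a_\lambda)a'\to a'$ in norm for all $a'\in A$. Thus $I=A$.
\end{proof}

\subsection{Reduction to factors}
\begin{prop}\label{induced}
The integrable ergodic actions of $G$ are exactly those induced from integrable ergodic actions of closed subgroups on factors.
\end{prop}
\begin{proof}
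The norm continuous elements of the centre $Z(N)$ are central multipliers of $A$. An irreducible representation of $A$ therefore defines a character $\omega$ on them. By Lemma \ref{ascoli}, the functional $z\mapsto\omega(\alpha_f(z))$ is normal on $Z(N)$ for every $f\in L^1(G)$. So the homomorphism sending a continuous $z$ to the function $g\mapsto\omega(\alpha_g^{-1}(z))$ extends to a normal equivariant homomorphism $Z(N)\to L^\infty(G)$. It is injective by ergodicity. Its image is a left invariant von Neumann subalgebra, hence equals $L^\infty(G/L)$ for a closed subgroup $L$ \cite{TT}. By the imprimitivity theorem \cite[\S10]{Ta1}, $N=\Ind_L^GN_0$ for an ergodic action of $L$ on a factor $N_0$.

It remains to compare integrability. The elements of $\Ind_L^GN_0$ are the functions $F:G\to N_0$ with $F(gl)=\alpha_l^{-1}(F(g))$. Write $g=ls$, with $s$ in a Borel section of $L\backslash G$. Then ${\rm d}g={\rm d}l\,{\rm d}\mu(s)$ for some measure $\mu$. If $\varphi_0$ is the weight (\ref{phi}) of $N_0$, then for $F\geq0$
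\[
\varphi(F)=\int_GF(g^{-1})\,{\rm d}g=\int\varphi_0(F(s^{-1}))\,{\rm d}\mu(s)\;.
\]
By (\ref{test}), one action is integrable if and only if the other is.
\end{proof}

\section{The quantum moment map}
In Sections \ref{momentum}--\ref{inner}, $G$ is a non-compact Lie group and $N$ is a factor.

\subsection{Momentum and its measurement}\label{momentum}
We work with amplifications $K\otimes H$, where $K$ is a separable Hilbert space. The algebras $N$, $N'$ and the group $\tG$ act on the second leg, and we omit $1\otimes$ from the notation. Fix a scalar product on $\tg$ and write $U_{\exp X}=e^{iD_X}$. Let $(K\otimes H)^1$ be the space of $C^1$ vectors, that is, the common domain of the $D_X$.

For a bounded operator $T$ between amplifications, put $\alpha_\gamma(T)=U_\gamma TU_\gamma^*$. We call $T$ {\sl Lipschitz} if
\[
\Lip(T)=\sup_{X\neq0}\|\alpha_{\exp X}(T)-T\|\,/\,|X|<\infty\;.
\]
Then $T$ preserves $C^1$ vectors, and $\delta_XT=D_XT-TD_X$ is bounded by $\Lip(T)|X|$. Lipschitz elements are dense in $A$.

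Let $\kk$ be an ideal of $\tg$, with orthonormal basis $(X_i)$, and let $\theta\in\kk^*$. The deviation of the momentum from $\theta$ is measured by
\[
|w|^\kk_\theta=\big\|\big(D_{X_i}w-\theta(X_i)w\big)_i\big\|\;,\qquad
|T|^\kk_\theta=\big\|\big(\delta_{X_i}T-\theta(X_i)T\big)_i\big\|\;,
\]
the norms being those of columns. We omit $\theta$ when $\theta=0$, and $\kk$ when $\kk=\tg$. The Leibniz rule gives
\begin{equation}\label{leibniz}
|Tw|^\kk_{\theta+\theta'}\;\leq\;|T|^\kk_\theta\,\|w\|+\|T\|\,|w|^\kk_{\theta'}\;,
\end{equation}
and the same holds with an operator in place of $w$.

The components of the momentum do not commute. A windowed Fourier transform nevertheless measures a momentum of size $t$ to within $\sqrt t$. Let $d=\dim\kk\geq1$. Fix $\kappa\in C_c^\infty(\kk)$, supported in the unit ball, with $\|\kappa\|_2=1$. For $t\geq1$ put
\[
(M_tw)(\theta)\;=\;(2\pi)^{-d/2}\int_\kk e^{-i\theta(Y)}\;t^{d/4}\kappa(\sqrt t\,Y)\;U_{\exp Y}w\;{\rm d}Y\;.
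\]
By Plancherel's theorem $M_t$ is an isometry $K\otimes H\to L^2(\kk^*)\otimes K\otimes H$. On the target, $\theta(X)$ denotes multiplication by that function of $\theta$.

\begin{lem}\label{measure}
For a Lipschitz operator $b$ on $H$, one has $\|bM_t-M_tb\|\leq\Lip(b)/\sqrt t$. There is a constant $C$ such that
\[
\|\theta(X)M_tw-M_tD_Xw\|+\|D_XM_tw-M_tD_Xw\|\;\leq\;C\sqrt t
\]
for all $t\geq1$, all unit vectors $X\in\kk$, and all $C^1$ unit vectors $w$ with $|w|^\kk\leq t$.
\end{lem}
\begin{proof}
By Plancherel's theorem we may estimate before the Fourier transform, where $|Y|\leq t^{-1/2}$. The first claim follows from $\|bU_{\exp Y}-U_{\exp Y}b\|\leq\Lip(b)|Y|$. Multiplication by $\theta(X)$ corresponds to the derivative $-i\partial_X$ in the variable $Y$. The derivative of the window has $L^2$ norm $O(\sqrt t)$. Finally,
\[
-i\partial_X\,U_{\exp Y}w=U_{\exp Y}D_{X'}w\;,\qquad D_XU_{\exp Y}w=U_{\exp Y}D_{X''}w\;,
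\]
with $X'=\frac{1-e^{-\ad Y}}{\ad Y}X$ and $X''=e^{-\ad Y}X$. Both lie in $\kk$ and differ from $X$ by $O(t^{-1/2})$.
\end{proof}

\subsection{Local frequencies and shift operators}
We call $\zeta\in\kk^*$ a {\sl local frequency} if there are unit vectors $v_n\in H^1$, numbers $F_n\to+\infty$ and an element $y\in A$ such that
\begin{equation}\label{locfreq}
|v_n|^\kk_{F_n\zeta}=o(F_n)\;,\qquad\inf_n\|y\,JyJ\,v_n\|>0\;.
\end{equation}
Let $\cZ(\kk)$ be the set of local frequencies. Since $JD_XJ=-D_X$, replacing $v_n$ by $Jv_n$ shows that $\cZ(\kk)=-\cZ(\kk)$. Replacing $v_n$ and $y$ by $U_\gamma v_n$ and $\alpha_\gamma(y)$ shows that $\cZ(\tg)$ is invariant under the coadjoint action. Therefore
\begin{equation}\label{hdef}
\h\;=\;\{X\in\tg\;:\;\zeta(X)=0\ \text{ for all }\zeta\in\cZ(\tg)\}
\end{equation}
is an ideal. It will be the ideal of Theorem \ref{B}.

We fix two positive Lipschitz elements $\chi,\chi_0\in A$ of norm one with $\chi\chi_0=\chi_0$. Suitable smooth functions of a non-zero self-adjoint Lipschitz element of $A$ will do. Let $\cT$ be the class of Lipschitz operators $T:H\to K\otimes H$, with $K$ arbitrary, that intertwine the actions of $N'$ and satisfy
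\begin{equation}\label{classT}
\chi T=T\;,\qquad 0\;\leq\;1-T^*T\;\leq\;2(1-\chi)\;.
\end{equation}
Such a $T$ is a contraction. It is isometric on the vectors fixed by $\chi$, and its range consists of such vectors. Hence $\cT$ is closed under composition, the auxiliary spaces being tensored.

We shall compose a large number of these operators, so an approximate isometry would not suffice. The next lemma provides an exact one.

\begin{lem}\label{normalize}
Let $s\in N$ be self-adjoint and Lipschitz, with $\|s-\chi\|\leq1/50$. There is a self-adjoint $q\in N$ with $\|q\|\leq2$ and $0\leq1-qsq\leq2(1-\chi)$, such that $\Lip(q)\leq C(\Lip(s)+\Lip(\chi))$ for a universal constant $C$.
\end{lem}
\begin{proof}
Consider the map
\[
k\;\longmapsto\;-2\,(1+\chi)^{-1}\big[(1+k)(s-\chi)(1+k)+k\chi k\big](1+\chi)^{-1}\;.
\]
It preserves the set of self-adjoint $k$ with $\|k\|\leq1/10$, and it is a contraction of ratio at most $1/2$ there. Its fixed point $k$ is therefore a Lipschitz function of the pair $(s,\chi)$. The fixed point for $(\alpha_\gamma(s),\alpha_\gamma(\chi))$ is $\alpha_\gamma(k)$, which gives the bound on $\Lip(k)$. Put $q=1+k$. Since
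\[
\tfrac12(1+\chi)k(1+\chi)=k\chi+\chi k+\tfrac12(1-\chi)k(1-\chi)\;,
\]
the fixed point equation reads $1-qsq=(1-\chi)+\frac12(1-\chi)k(1-\chi)$.
\end{proof}

\begin{prop}\label{shift}
Let $\kk$ be an ideal of $\tg$, let $\zeta\in\cZ(\kk)$ and let $\varepsilon>0$. There are $T\in\cT$ and $F>0$ such that $|T|^\kk_{F\zeta}\leq\varepsilon F$.
\end{prop}
\begin{proof}
{\sl Step 1: from vectors to operators.} For $f\in C_c^\infty(\tG)$ and $v\in H$, define $\Xi_{f,v}\in L^2(\tG)\otimes H$ by $\Xi_{f,v}(\gamma)=f(\gamma)U_\gamma v$. Put
\[
z_{f,v}\,J\Lambda(y)\;=\;JyJ\,\Xi_{f,v}\qquad(y\in\n)\;.
\]
By (\ref{phi}), $\int_G\|JyJ\,U_g^{-1}v\|^2{\rm d}g=\|\Lambda(y)\|^2\|v\|^2$. So $z_{f,v}$ extends to an operator $H\to L^2(\tG)\otimes H$ with
\begin{equation}\label{zbound}
\|z_{f,v}\|\;\leq\;C\,\|f\|_\infty\|v\|\;,
\end{equation}
where $C$ depends only on a compact set containing the support of $f$. This operator intertwines the actions of $N'$.

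The operator $\alpha_\gamma(z_{f,v})$ is obtained in the same way from the vector $\Delta(\gamma)^{-1/2}U_\gamma\Xi_{f,v}$. This has two consequences. First, let $\lambda$ denote the left regular representation of $\tG$. Then $U_\gamma\Xi_{f,v}=(\lambda_\gamma^{-1}\otimes1)\Xi_{\lambda_\gamma f,v}$, and so
\begin{equation}\label{ztrans}
\alpha_\gamma\big(z_{f,v}^*\,a\,z_{f,v}\big)\;=\;\Delta(\gamma)^{-1}\,z_{\lambda_\gamma f,v}^*\,\alpha_\gamma(a)\,z_{\lambda_\gamma f,v}\qquad(a\in N)\;.
\end{equation}
Second, let $v\in H^1$ and $X\in\kk$, and let $f$ be supported in the identity component. Write $\Ad(\gamma^{-1})X=\sum_ic_i(\gamma)X_i$. Then $D_X\Xi_{f,v}=\sum_i\Xi_{fc_i,D_{X_i}v}$, whence
\begin{equation}\label{zder}
\delta_Xz_{f,v}\;=\;\sum_iz_{fc_i,D_{X_i}v}+\tfrac i2\,{\rm d}\Delta(X)\,z_{f,v}\;.
\end{equation}
The same formula for the ideal $\tg$ shows that $z_{f,v}$ is Lipschitz.

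\medskip\noindent
{\sl Step 2: a non-zero limit.} Take $v_n$, $F_n$ and $y$ as in (\ref{locfreq}). We may assume $y\in A_0$. By Lemma \ref{simple}, $y$ is a norm limit of finite sums of products $a'\chi_0a$ with $a,a'\in A$ Lipschitz. After passing to a subsequence, we thus find a Lipschitz element $u=\chi_0a$ with $\inf_n\|u\,JyJ\,v_n\|>0$. Note that $\chi u=u$.

Choose $f\neq0$ supported so close to the unit that, for $\gamma$ in its support and all $n$,
\begin{equation}\label{support}
|\zeta\circ\Ad(\gamma^{-1})-\zeta|\leq\varepsilon/2\;,\qquad\|u\,JyJ\,U_\gamma v_n\|\geq\eta>0\;.
\end{equation}
The second condition can be met because $u$ and $y$ are norm continuous. Put $z_n=u\,z_{f,v_n}$ and $r_n=z_n^*z_n$. The $r_n$ commute with $N'$, so they lie in $N$. By (\ref{zbound}) and (\ref{ztrans}) they are bounded and Lipschitz {\sl uniformly in $n$}. Passing to a subsequence, we let $r_n$ converge $\sigma$-weakly to a positive Lipschitz element $r$. It is not zero, because
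\[
\langle r_nJ\Lambda(y),J\Lambda(y)\rangle\;\geq\;\eta^2\|f\|_2^2\;.
\]

\medskip\noindent
{\sl Step 3: normalization.} For some $a\in A_0$, the product $a^*ra$ is a non-zero positive element of $A$. By Lemma \ref{simple} there are therefore Lipschitz elements $a_1,\dots,a_m\in A$ with $\|\sum_ja_j^*ra_j-\chi\|<1/100$. By Lemma \ref{ascoli}, the elements $s_n=\sum_ja_j^*r_na_j$ satisfy $\|s_n-\chi\|\leq1/50$ for large $n$. They are uniformly Lipschitz. Let $q_n$ be given by Lemma \ref{normalize}, and form the column
\[
T_n\;=\;(z_n\,a_j\,q_n)_{j=1}^m\;:\;H\longrightarrow\C^m\otimes L^2(\tG)\otimes H\;.
\]
Then $T_n^*T_n=q_ns_nq_n$ and $\chi T_n=T_n$. So $T_n\in\cT$.

\medskip\noindent
{\sl Step 4: the frequency of $T_n$.} For $X\in\kk$, let $\mu_X$ be the operator of multiplication by $\zeta(\Ad(\gamma^{-1})X)$ on the support of $f$. Substitute $D_{X_i}v_n=F_n\zeta(X_i)v_n+o(F_n)$ into (\ref{zder}) and use (\ref{zbound}). This gives $\delta_Xz_{f,v_n}=F_n\mu_Xz_{f,v_n}+o(F_n)$ in norm. The elements $u$, $a_j$ and $q_n$ and their derivatives are bounded uniformly in $n$. Hence
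\[
\delta_XT_n\;=\;F_n\,\mu_XT_n+o(F_n)\;.
\]
As $\|T_n\|\leq1$, the first condition in (\ref{support}) gives $|T_n|^\kk_{F_n\zeta}\leq(\varepsilon/2+o(1))F_n$.
\end{proof}

\subsection{The cooling procedure}
\begin{prop}\label{cooling}
The local frequencies do not span $\tg^*$. In other words, $\h\neq0$.
\end{prop}
\begin{proof}
Suppose that they do. Fix a smooth compactly supported probability density $k$ on $\tG$ and an approximate unit $(a_\lambda)$ of $A$. The operators $b_\lambda=J\alpha_k(a_\lambda)J$ are positive contractions in $N'$. They are uniformly Lipschitz and tend strongly to $1$. Define
\[
\Phi_\lambda(t)=\inf\big\{\langle b_\lambda w,w\rangle\;:\;w\in(\ell^2\otimes H)^1,\ \|w\|=1,\ \chi w=w,\ |w|\leq t\big\}\;.
\]
We take $t$ large enough for this set to be non-empty. We shall prove three properties that cannot hold together:
\begin{enumerate}
\item[(a)] for fixed $t$, $\ \Phi_\lambda(t)\to1$ along the net;
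\item[(b)] for fixed $\lambda$, $\ \Phi_\lambda(t)\to0$ as $t\to\infty$;
\item[(c)] $\Phi_\lambda(t/2)\leq\Phi_\lambda(t)+C/\sqrt t$ for $t\geq t_0$, with $C$ and $t_0$ independent of $\lambda$.
\end{enumerate}
Indeed, summing (c) over $2t,4t,\dots$ and using (b) gives $\Phi_\lambda(t)\leq3C/\sqrt t$ for all $\lambda$ and all $t\geq t_0$. This contradicts (a).

For (a), let $\varepsilon>0$. Choose a probability density $k'$ so close to the unit that $\|U(k')w-w\|\leq\varepsilon$ whenever $|w|\leq t$. For $w$ as in the infimum,
\[
\|(1-b_\lambda)w\|\;\leq\;\varepsilon+\|(1-b_\lambda)\,\chi\,U(k')\|\;.
\]
The last term tends to $0$ by Lemma \ref{rellich}.

For (b), recall that $b_\lambda$ is not invertible, because $G$ is not compact. So its spectral projection $p'\in N'$ for $[0,\varepsilon]$ is not zero. Since $N$ is a factor, $\chi_0p'\neq0$. Pick $v$ in the range of $p'$ with $\|\chi_0v\|=1$. Approximate it by $v'\in H^1$, and take $w=\chi_0v'/\|\chi_0v'\|$. Then $\langle b_\lambda w,w\rangle\leq2\varepsilon$ if $v'$ is close enough to $v$.

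Property (c) is trivial if $\tg=0$. Otherwise choose a basis $\zeta_1,\dots,\zeta_d$ of $\tg^*$ in $\cZ(\tg)$. Proposition \ref{shift}, applied to $\pm\zeta_j$, gives operators $T_j^\pm$ and numbers $F_j^\pm$. For $\theta=\sum_j\theta_j\zeta_j$, let $T_\theta\in\cT$ be the composition over $j$ of $1+\lfloor|\theta_j|/F_j^\pm\rfloor$ copies of $T_j^\pm$, the sign being that of $\theta_j$. By (\ref{leibniz}), $|T_\theta|_\theta\leq\varepsilon\sum_j|\theta_j|+C_\varepsilon$. We fix $\varepsilon$ so small that
\begin{equation}\label{Ttheta}
|T_\theta|_\theta\;\leq\;\tfrac18|\theta|+C\qquad(\theta\in\tg^*)\;.
\end{equation}
We embed all auxiliary spaces in $\ell^2$. The map $\theta\mapsto T_\theta$ is then Borel and takes countably many values.

Let $w$ be as in the infimum defining $\Phi_\lambda(t)$. We measure its momentum and cancel the result:
\[
w'(\theta)\;=\;T_{-\theta}\,(M_tw)(\theta)\;.
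\]
This is a vector in an amplification of $H$, which we identify with $\ell^2\otimes H$, and $\chi w'=w'$. By Lemma \ref{measure},
\begin{equation}\label{moments}
\big\||\theta|\,M_tw\big\|\leq t+O(\sqrt t)\;,\qquad\Big(\int|(M_tw)(\theta)|_\theta^2\,{\rm d}\theta\Big)^{1/2}=O(\sqrt t)\;.
\end{equation}
With (\ref{leibniz}) and (\ref{Ttheta}), this shows that $w'$ is a $C^1$ vector and that $|w'|\leq t/8+O(\sqrt t)$. By (\ref{classT}) and Lemma \ref{measure},
\[
0\;\leq\;1-\|w'\|^2\;\leq\;2\,\|(1-\chi)M_tw\|\;=\;O(1/\sqrt t)\;.
\]
Finally, the $T_\theta$ are contractions that commute with $b_\lambda^{1/2}$, so
\[
\langle b_\lambda w',w'\rangle\;\leq\;\langle b_\lambda M_tw,M_tw\rangle\;\leq\;\langle b_\lambda w,w\rangle+O(1/\sqrt t)\;.
\]
All constants are independent of $w$ and $\lambda$. For large $t$ the vector $w'/\|w'\|$ is thus admissible for $\Phi_\lambda(t/2)$, and (c) follows.
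\end{proof}

\subsection{From missing frequencies to inner automorphisms}\label{inner}
Call a vector $w\in(K\otimes H)^1$ {\sl localized} if $\chi w=J\chi Jw=w$.

\begin{lem}\label{compare}
Let $\kk\supset\h$ be an ideal such that all elements of $\cZ(\kk)$ vanish on $\h$. For every $\varepsilon>0$ there is a constant $C$, independent of $K$, such that
\[
|w|^\h\;\leq\;\varepsilon\,|w|^\kk+C\,\|w\|\qquad\text{for all localized }w\;.
\]
\end{lem}
\begin{proof}
Put $E=\chi J\chi J$, and write $\theta_\h$ for the restriction of $\theta\in\kk^*$ to $\h$. We claim that for some $C$
\begin{equation}\label{pointwise}
|\theta_\h|\,\|Ev\|\;\leq\;\tfrac\varepsilon2\,|\theta|\,\|v\|+C\big(|v|^\kk_\theta+\|v\|\big)\qquad(v\in H^1,\ \theta\in\kk^*)\;.
\end{equation}
Otherwise this fails with $C=n$ for some unit vector $v_n$ and some $\theta_n$. Put $F_n=|\theta_n|$. Then $F_n\geq n$, $|v_n|^\kk_{\theta_n}\leq F_n/n$, $\|Ev_n\|\geq\varepsilon/2$ and $|(\theta_n)_\h|\geq\varepsilon F_n/2$. A limit point of $\theta_n/F_n$ is thus a local frequency that does not vanish on $\h$. This proves the claim. By Minkowski's inequality, (\ref{pointwise}) also holds on $(K\otimes H)^1$.

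Let $w$ be a localized unit vector and put $t=\max(1,|w|^\kk)$. Differentiating $Ew=w$ gives $(1-E)D_Xw=(\delta_XE)w=O(1)$. By Lemma \ref{measure} for the ideal $\kk$,
\[
E\,\theta(X)M_tw\;=\;M_tED_Xw+O(\sqrt t)\;=\;M_tD_Xw+O(\sqrt t)\qquad(X\in\h,\ |X|=1)\;.
\]
Apply (\ref{pointwise}) to $v=(M_tw)(\theta)$ and take $L^2$ norms in $\theta$. The estimates (\ref{moments}) hold for $\kk$ as well, so we get $|w|^\h\leq\frac\varepsilon2t+O(\sqrt t)$. The lemma follows.
\end{proof}

We can now prove Theorem \ref{B}. We know that $\h\neq0$. The operator $P=\chi_0J\chi_0J$ is not zero, since $N$ is a factor, and it maps $H^1$ to localized vectors.

{\sl First, $\cZ(\h)=\{0\}$.} Suppose that $0\neq\zeta\in\cZ(\h)$. Proposition \ref{shift} gives $T\in\cT$ and $F>0$ with $|T|^\h_{F\zeta}\leq F|\zeta|/2$. Let $w_0\in H$ be a localized unit vector. The vectors $w_m=T^mw_0$ are again localized unit vectors. By (\ref{leibniz}),
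\[
|w_m|=O(m)\;,\qquad|w_m|^\h\;\geq\;mF|\zeta|-|w_m|^\h_{mF\zeta}\;\geq\;\tfrac12mF|\zeta|-|w_0|^\h\;.
\]
But Lemma \ref{compare} applies to $\kk=\tg$ by (\ref{hdef}), and gives $|w_m|^\h=o(m)$. This is a contradiction.

{\sl Next, $\h$ acts norm continuously on a corner.} Lemma \ref{compare} now applies to $\kk=\h$. With $\varepsilon=\frac12$ it gives
\begin{equation}\label{bounded}
|w|^\h\leq C\,\|w\|\qquad\text{for all localized }w\;.
\end{equation}
Hence $\|(U_{\exp X}-1)P\|\leq C|X|$ for $X\in\h$. It follows that $\|\alpha_{\exp X}(PaP)-PaP\|\leq2C|X|\,\|a\|$ for all $a\in N$. Now $PaP=\chi_0a\chi_0\cdot J\chi_0^2J$, and the second factor is Lipschitz of norm one. In a factor one has $\|xx'\|=\|x\|\,\|x'\|$ for $x\in N$ and $x'\in N'$. Therefore
\[
\|\alpha_{\exp X}(\chi_0a\chi_0)-\chi_0a\chi_0\|\;\leq\;C'|X|\,\|a\|\;.
\]
Let $p\neq0$ be the spectral projection of $\chi_0$ for $[\frac12,1]$. Every $x\in pNp$ equals $\chi_0a\chi_0$ for some $a$ with $\|a\|\leq4\|x\|$. Thus $\|\alpha_{\exp X}(x)-x\|\leq4C'|X|\,\|x\|$ on $pNp$.

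{\sl Finally, $\h$ acts by inner automorphisms.} For small $X\in\h$ there is a unitary $u\in N$, close to $1$, such that $\beta=\Ad u\circ\alpha_{\exp X}$ fixes $p$. The restriction of $\beta$ to $pNp$ is at distance less than $2$ from the identity. By the theorem of Kadison and Ringrose \cite{KR}, it equals $\Ad v$ for a unitary $v\in pNp$. Choose partial isometries $u_j$ with $u_j^*u_j\leq p$ and $\sum_ju_ju_j^*=1$. The unitary $\sum_j\beta(u_j)vu_j^*$ then implements $\beta$ on $N$. So $\alpha_{\exp X}$ is inner for small $X\in\h$, and hence for all $X\in\h$.

If $\h=\tg$, then (\ref{bounded}) and Lemma \ref{rellich} show that the localized unit vectors of $H$ form a relatively compact set. So $P$ has finite rank, and so does $pJpJ$. The factor $pNp$ acts faithfully on the range of $pJpJ$, and is therefore finite-dimensional. Thus $N$ is of type I. This completes the proof of Theorem \ref{B}.\qed

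\subsection{Semisimple groups and the discrete series}\label{semisimple}
We use the following standard fact. Suppose that a connected, simply connected Lie group, whose Lie algebra has no second cohomology, acts on a factor $N$ by inner automorphisms. Then the action is $\Ad\pi$ for a continuous unitary representation $\pi$ with values in $N$. Indeed, the resulting homomorphism into the Polish group of unitaries of $N$ modulo scalars is Borel, hence continuous, and it lifts by Bargmann's theorem \cite{Ba}.

Passing to a finite cover does not affect integrability. So let $G$ be a direct product of connected simple Lie groups with finite centres, some of which may be compact. Let it act integrably and ergodically on a factor $N$. We prove the following assertion, which contains Theorem \ref{A}:

\medskip\noindent
{\sl The action is a tensor product of actions $(B(H_\pi),\Ad\pi)$, with one irreducible square-integrable projective representation $\pi$ for each non-compact simple factor, and of an ergodic action of the product of the compact simple factors.}

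\medskip
We argue by induction on the number of simple factors. There is nothing to prove if $G$ is compact or trivial. Otherwise let $\h$ be given by Theorem \ref{B}.

We claim that $\h\cap\g\neq0$. If not, then $\tg=\g\oplus\R$, so $\varphi$ is not a trace. Moreover $[\g,\h]=0$, so $\h$ is the modular direction $\R$. The modular group is then inner, and $N$ is semifinite \cite{Ta2}. The group $G$ scales the trace by a character, which must be trivial. By Section \ref{defs}, $\varphi$ is a trace. This contradiction proves the claim.

We can therefore write $G=G_1\times G'$, where $G_1$ is simple and acts by inner automorphisms. Let $\rho$ be a representation in $N$ of the universal cover of $G_1$ that implements them. For $g'\in G'$, the representation $\alpha_{g'}\circ\rho$ implements the same automorphisms. It differs from $\rho$ by a character, so it equals $\rho$. Thus $G'$ fixes pointwise the von Neumann algebra $B$ generated by $\rho$. The centre of $B$ is then fixed by $G$, so $B$ is a factor. Connected semisimple groups are of type I \cite{HC1}. Hence $B=B(H_\pi)$ for an irreducible projective representation $\pi$ of $G_1$, and
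\[
N\;=\;B(H_\pi)\,\bar\otimes\,N_1\;,\qquad\alpha_{(g_1,g')}\;=\;\Ad\pi(g_1)\otimes\alpha'_{g'}\;,
\]
where $\alpha'$ is an ergodic action of $G'$ on the factor $N_1=B'\cap N$.

Evaluate (\ref{phi}) for a non-zero integrable $x\geq0$ on a product of faithful normal states. By Fubini's theorem, suitable slices of $x$ satisfy (\ref{test}) for $\alpha'$ and for $\Ad\pi$. So both actions are integrable. A non-zero positive operator on $H_\pi$ dominates one of rank one, and hence $\pi$ is square-integrable. The induction hypothesis, applied to $\alpha'$, finishes the proof.\qed

\subsection{The group of the hyperbolic plane and its twists}
We prove Theorem \ref{C}. By Proposition \ref{induced}, we must find the integrable ergodic actions of closed subgroups $L\subset G=PSL_2(\R)$ on factors $N_0$. Up to conjugacy, the identity component $L^0$ is trivial, $SO(2)$, isomorphic to $\R$, $\bS$ or $G$. The subgroups $SO(2)$ and $\bS$ are their own normalizers. We use the facts on small groups collected in Appendix \ref{small}.

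If $L$ is discrete, it must be finite, and so it is conjugate to a subgroup of $SO(2)$. For $L\subset SO(2)$ one has $N_0=\C$. This gives (i). The case $L^0\simeq\R$ does not occur. If $L=\bS$, then $N_0$ is of type I. The Lie algebra of $\bS$ has no second cohomology, so the action comes from an irreducible unitary representation. The characters of $\bS$ are not square-integrable, while $H_\pm$ are \cite{DM}. This gives (ii). If $L=G$, Theorem \ref{A} applies. The square-integrable projective representations are those of (iii), by Puk\'anszky's Plancherel formula for the universal cover \cite{Pu}.\qed

\medskip
We turn to Corollary \ref{D}. A Galois object is an integrable ergodic action for which $N\rtimes G$ is a factor \cite[Proposition 2.1]{BGNT}. For $N=B(H_\pi)$, the crossed product is $B(H_\pi)$ tensored with the von Neumann algebra of a projective regular representation that contains $\bar\pi$. If it were a factor, that representation would be a multiple of $\bar\pi$, and the Casimir operator would act on it as a scalar. But it acts as a differential operator of order two. By Theorem \ref{A}, this proves the first claim.

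The crossed product of $\Ind_L^GN_0$ by $G$ is an amplification of $N_0\rtimes L$ \cite{Ta1}. In cases (i) and (ii) of Theorem \ref{C}, it is thus an amplification of the group von Neumann algebra of $K$ or of $\bS$. The former is a factor only for trivial $K$. The latter has two summands. So $L^\infty(G)$ is the only Galois object. Finally, a dual unitary $2$-cocycle is determined up to cohomology by its Galois object \cite{DC,BGNT}.\qed

\appendix
\section{Complements}
\subsection{Strongly closed invariant products}\label{closed}
Let $G$ be unimodular and $K$ compact, and give $M=G/K$ the image of Haar measure. Let $\mathcal E\subset L^1(M)\cap L^2(M)$ be an invariant subspace, dense in $L^2(M)$. Suppose that an invariant product $\star$ makes $\mathcal E$ a Hilbert algebra for complex conjugation and the $L^2$ scalar product, and that $\int u\star v=\int uv$. Let $N$ be the von Neumann algebra generated by the left multiplications $L_u$, and let $\tau$ be its canonical trace.

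\medskip\noindent
{\sl The action of $G$ on $N$ is integrable and ergodic.}

\medskip
Indeed, for $u,v\in\mathcal E$, Fubini's theorem gives
\[
\int_G\|\alpha_g(L_u)v\|^2\,{\rm d}g\;=\;\int_G\langle g\cdot(\bar u\star u),\,v\star\bar v\rangle\,{\rm d}g\;=\;\|u\|^2\,\|v\|^2\;.
\]
Right multiplication by $v$ is bounded, so this identity extends to all left bounded $u\in L^2(M)$. Thus $\int_G\alpha_g(x^*x)\,{\rm d}g=\tau(x^*x)1$ whenever $\tau(x^*x)<\infty$, and the action is integrable. Let $p\neq0$ be an invariant projection, and choose such an $x$ with $xp\neq0$. Comparing the identities for $x$ and for $xp$ gives $\tau(x^*x)\,p=\tau(px^*xp)\,1$. So $p=1$.

\subsection{Groups of dimension at most two}\label{small}
Let $L$ act integrably and ergodically on $N$. We begin with a general remark. Let $x\geq0$ be integrable and let $0\leq k\in C_c(L)$. For a closed subgroup $L'$, the function $g\mapsto\int_{L'}k(l^{-1}g)\,{\rm d}l$ is bounded, so $\alpha_k(x)$ is $L'$-integrable. Hence $L'$ acts integrably. If $L'$ is normal, the $L'$-average of $\alpha_k(x)$ is $L/L'$-integrable. Hence $L/L'$ acts integrably and ergodically on the fixed point algebra $N^{L'}$.

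\medskip\noindent
{\bf 1.} {\sl If $L$ is discrete and $N$ is a factor, then $L$ is finite and $N$ is finite-dimensional.} Suppose that $L$ is infinite. Theorem \ref{B} forces $\h=\tg=\R$. So $\varphi$ is not a trace, and $N$ is of type I. But the usual trace is invariant, so $\varphi$ is a trace by Section \ref{defs}. Hence $L$ is finite, and $N$ is finite-dimensional by \cite{HLS}.

\medskip\noindent
{\bf 2.} {\sl If $L\subset SO(2)$, then $N$ is commutative. If $L=\R$, then $N\simeq L^\infty(\R)$ with the translation action.} In both cases each non-zero eigenspace of the action is spanned by a unitary, and the eigenvalues form a group. In the first case this group is cyclic, so one unitary generates $N$.

In the second case, let $x\geq0$ be integrable and non-zero. The eigenoperators $\hat x(\nu)=\int e^{-i\nu t}\alpha_t(x)\,{\rm d}t$ depend $\sigma$-weakly continuously on $\nu$, and $\hat x(0)\neq0$. So every $\nu\in\R$ has a unitary eigenoperator $u_\nu$. Let $\nu'\neq0$. For $\nu\in\mathbb Q\nu'$, the unitaries $u_\nu$ and $u_{\nu'}$ are multiples of powers of a single unitary, and so they commute. By continuity $u_{\nu'}$ commutes with every $\hat x(\nu)$, and hence with $x$. Thus all the $u_\nu$ are central, hence so are the $\hat x(\nu)$, and $N$ is commutative. Proposition \ref{induced} now gives $N\simeq L^\infty(\R)$.

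\medskip\noindent
{\bf 3.} {\sl If $L^0\simeq\R$, then $N$ is not a factor.} The discrete group $L/L^0$ acts integrably and ergodically on $N^{L^0}$. By Proposition \ref{induced} and item 1, this algebra has a minimal projection $p$. Then $L^0$ acts integrably and ergodically on $pNp$, which is not a factor by item 2.

\medskip\noindent
{\bf 4.} {\sl If $L=\bS$ and $N$ is a factor, then $N$ is of type I.} Write $\bS=\bA\ltimes\bV$, with dilations $\bA$ and translations $\bV$. By item 2, $N^\bV\simeq L^\infty(\bA)$. Put $Q=N\rtimes\bV$. Since $\bV$ acts integrably, the natural representation of $Q$ on $H$ is normal, with image $J(N^\bV)'J$ \cite[Theorem 5.3]{Va}. So $Q$ has an $\bA$-invariant direct summand of type I, whose centre is $L^\infty(\bA)$ with the translation action.

The dual action of $\hat\bV$ and the action of $\bA$ combine to an action of $\bA\ltimes\hat\bV$ on $Q$. Since $N$ is a factor, $\hat\bV$ is ergodic on $Z(Q)=L^\infty(Y)$. Hence all of $Q$ is of type I. Moreover $Y$ contains a free $\bA$-orbit of positive measure. So $Y$ is, up to a null set, a one-dimensional homogeneous space of $\bA\ltimes\hat\bV$. On such a space $\hat\bV$ acts either trivially or simply transitively, and ergodicity excludes the first alternative.

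Thus $Z(Q)$ contains a unitary representation $(z_v)$ of $\bV$ that transforms under the dual action like the canonical unitaries $\lambda_v\in Q$. The unitaries $\lambda_vz_v^*$ are fixed by the dual action, so they lie in $N$, and they implement the action of $\bV$. Therefore $Q\simeq N\,\bar\otimes\,L^\infty(\hat\bV)$, and $N$ is of type I.

\end{document}
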